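# Symplectic packing in dimension 4 without gauge theory

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a new proof of Biran's theorem on full packings of symplectic 4-manifolds by equal balls. It uses neither Seiberg–Witten theory, Gromov invariants nor inflation. The symplectic forms come from the Hahn–Banach theorem, and the remaining quoted results are classical.

## 1. Introduction

Let $(M,\Omega)$ be a closed connected symplectic 4-manifold, with volume $Vol(M,\Omega)=\frac12\int_M\Omega^2$. A *packing* by balls of radii $\lambda_1,\dots,\lambda_N$ is a symplectic embedding into $M$ of the disjoint union of the closed balls of these radii in $(\mathbb R^4,\omega_{std})$. Write $v_N(M,\Omega)$ for the supremum of the fraction of the volume covered by $N$ equal balls. If $v_N=1$ we speak of a *full packing*.

Gromov [Gr] found the first obstructions to full packings. McDuff and Polterovich [MP] translated the problem into that of finding symplectic forms on blow-ups. Biran [B1] then proved, for a large class of manifolds, that the obstructions disappear beyond an explicit value of $N$. His proof obtains pseudo-holomorphic curves from the Seiberg–Witten wall-crossing formula and Taubes' theorem [T], and then inflates along them following Lalonde and McDuff [McD]. Li and Liu [LL] extended the method to all manifolds with $b_2^+=1$. Every proof of the theorem that we know of rests on Taubes' theorem.

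In this paper we argue in the opposite direction. If the required class on the blow-up contains no taming form, convexity provides an extremal positive current that obstructs it. This current has negative square, and we show directly that it is a curve. For a generic almost complex structure the curve is an exceptional sphere, and Biran's numerical hypothesis excludes it. Thus no curve of positive square has to be found, no moduli space is counted or compactified, and irrational classes need no separate treatment. The price is a few pages of integral estimates, given in full in Section 3.

The duality between taming forms and currents is Sullivan's [Su]; see [Ca] for a recent use of it in dimension 4. The closest work on the analytic side is OpenAI's paper [O] on Donaldson's tamed-to-compatible question. We take two ideas from it. The first is that the heat kernel turns a self-intersection number into a bound on the variation of tangent planes. The second is that this bound, combined with a small transverse moment, shows that the part of a current with positive density is closed. We prove what we need afresh, in a setting where it is much shorter. What we add is that an extremal current has constant density, the extraction of a curve from it, and the application to packings.

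## 2. Main results

Let $c_1$ be the first Chern class of $(M,\Omega)$.

**Definition 2.A** ([B1])**.** Set
$$\mathcal D_\Omega=\{B\in H_2(M;\mathbb Z)\mid \Omega(B)>0,\ c_1(B)\ge2,\ B\cdot B\ge0\},\qquad d_\Omega=\inf_{B\in\mathcal D_\Omega}\frac{\Omega(B)}{c_1(B)},$$
with $d_\Omega=\infty$ if $\mathcal D_\Omega$ is empty.

**Theorem 2.B.** *Suppose that $b_2^+(M)=1$ and $0<d_\Omega\le\infty$. Then*
$$v_N(M,\Omega)\ge\min\Big\{1,\frac{Nd_\Omega^2}{2Vol(M,\Omega)}\Big\}.$$
*Hence there is a full packing by $N$ equal balls whenever $N\ge 2Vol(M,\Omega)/d_\Omega^2$.*

Biran states this for the class $\mathcal C$ of manifolds not of Seiberg–Witten simple type. As noted in [B1], all of these have $b_2^+=1$, so his theorem is included. In Section 4 we prove the sharper version for unequal balls, which is also in [B1]. It is deduced from the following criterion. Throughout, a *curve* is a simple $J$-holomorphic map from a closed connected Riemann surface.

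**Theorem 2.C.** *Let $(X,\omega)$ be a closed connected symplectic 4-manifold with $b_2^+=1$, and let $J$ be compatible with $\omega$. Let $a\in H^2(X;\mathbb R)$ satisfy $a^2>0$ and $a\cdot[\omega]>0$. If $a(\Gamma)>0$ for every curve $\Gamma$ with $\Gamma\cdot\Gamma<0$, then $a$ is represented by a symplectic form taming $J$.*

**Remark 2.D.** This is a criterion of Nakai–Moishezon type. The analogy between that criterion and inflation was pointed out in [B2]. For complex surfaces, proofs by currents are due to Buchdahl [Bu] and Lamari [La]. Almost complex versions on certain rational manifolds were obtained through Taubes' theory in [LZ, Z].

## 3. Complex cycles and taming forms

Apart from basic functional analysis and Moser's theorem, we use the following standard results.

**(H) The heat kernel** [BGV, Ch. 2]. On a closed Riemannian 4-manifold, let $H_t(x,y)$ be the kernel of $e^{-t\Delta}$ on 2-forms. Away from the diagonal it is $O(t^k)$ for all $k$. Near the diagonal it has a uniform asymptotic expansion $(4\pi t)^{-2}e^{-\mathrm{dist}^2/4t}\sum t^k\Phi_k$ with smooth coefficients. The coefficient $\Phi_0$ is parallel transport multiplied by $1+O(\mathrm{dist}^2)$.

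**(A) Allard's theorem** [A], [Si, §§17, 24, 42]. Let $m$ be a finite measure on the bundle of tangent 2-planes of a closed Riemannian manifold, with projection $\mu$. Suppose that $\int\operatorname{div}_\eta V\,dm(\eta)=0$ for all vector fields $V$. Then the density $\theta(x)=\lim_{\rho\to0}\mu(D_\rho(x))/\pi\rho^2$ exists everywhere, where $D_\rho$ is the geodesic ball. If $\theta=1$ $\mu$-almost everywhere, there is $\delta>0$ with the following property. Near any point of $\operatorname{supp}\mu$ with $\theta<1+\delta$, the support is a smooth embedded minimal surface, and $m$ is its area measure, carried by its tangent planes.

**(Hu) Huber's theorem** [Hu]. A complete connected oriented surface whose Gauss curvature has integrable negative part is conformally a closed Riemann surface with finitely many points removed.

**(J) Basic facts on curves** in a closed symplectic 4-manifold with compatible $J$ [MS, §§2.6, 4.1], [W, Theorem A.4].

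- A $J$-holomorphic punctured disc of finite area extends over the puncture.
- Distinct curves have nonnegative intersection number.
- A curve of genus $g$ satisfies $\Gamma\cdot\Gamma\ge c_1(\Gamma)+2g-2$.
- Given an open set $W$, one can perturb $J$ on $W$, keeping it compatible, so that every curve meeting $W$ has nonnegative index: $c_1(\Gamma)+g-1\ge0$.

### Complex cycles

Let $(X,\omega)$ be a closed connected symplectic 4-manifold, with compatible $J$ and metric $\omega(\cdot,J\cdot)$. Let $\mathbb P$ be the compact space of complex tangent lines. We identify a line with its unit bivector $v\wedge Jv$, and bivectors with 2-forms. The letters $\xi,\eta$ denote lines at the points $x,y$ respectively.

A *complex cycle* is a finite measure $m\ge0$ on $\mathbb P$ such that $\int d\alpha(\xi)\,dm=0$ for all 1-forms $\alpha$. It defines a class $[m]\in H_2(X;\mathbb R)$, with $\omega([m])=m(\mathbb P)$. Every curve defines a complex cycle. We call $m$ *extremal* if every complex cycle $m'\le m$ is a multiple of $m$.

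Fix a complex cycle $m$ and let $\mu$ be its projection to $X$. Below, $C$ denotes positive constants independent of the points and of the scale parameters.

Fix $\rho_0$ smaller than the injectivity radius. Put $r(x,y)=\phi(\mathrm{dist}(x,y))$, where $\phi$ is smooth, equals the identity near $0$, satisfies $0\le\phi'\le1$, and is constant on $[\rho_0,\infty)$. Let $P:T_yX\to T_xX$ be parallel transport along the shortest geodesic when $\mathrm{dist}\le\rho_0$, cut off smoothly further away. Set $u=\frac12\nabla_y r^2$. For a unit vector $v\in T_xX$ we have
$$|u|\le r,\qquad \tfrac12\nabla_xr^2=-Pu,\qquad \nabla_yu=\mathrm{Id}+O(r^2),\qquad \nabla_y(P^*v)=O(r).$$

By Wirtinger's inequality, the function $x\mapsto\omega_x(P\eta)$ has a local maximum, equal to $1$, at $x=y$. Therefore
$$\omega_x(P\eta)=1+O(r^2).\tag{1}$$
In particular $(\nabla_V\omega)(\eta)=0$ for every vector field $V$, and so $d(\iota_V\omega)(\eta)=(L_V\omega)(\eta)=\operatorname{div}_\eta V$. This gives
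$$\int\operatorname{div}_\eta V\,dm(\eta)=0.\tag{2}$$
Thus (A) applies, and $\mu$ has a density $\theta$.

Write $\top$ and $\perp$ for the components along and normal to $\eta$, and $\nabla^\xi$ for the gradient along $\xi$. With $G_t=(4\pi t)^{-1}e^{-r^2/4t}$, define
$$f_t(x)=\int G_t\,dm(\eta),\qquad p_t(x)=\frac1t\int|u^\perp|^2G_t\,dm(\eta),\qquad e_t(\xi)=\frac1t\int|\xi-P\eta|^2G_t\,dm(\eta).$$
Up to an exponentially small error, $f_t(x)$ is an average of the ratios $\mu(D_\rho(x))/\pi\rho^2$ with weight $\rho^3e^{-\rho^2/4t}d\rho/8t^2$. Hence $f_t\to\theta$ pointwise as $t\to0$.

Part 1 of the next lemma is the Gaussian form of the monotonicity formula, familiar from Huisken's work [Hs]. Parts 2 and 3 adapt the two ideas taken from [O].

**Lemma 3.A.** *The following hold for $0<t\le1$.*

1. *For some $\Lambda\geq0$, the function $F_t=e^{\Lambda t}f_t$ is nondecreasing in $t$. Moreover,*
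$$\int r^kG_t\,dm(\eta)\le Ct^{k/2}\quad(k=0,1,2),\qquad \mu(D_\rho(x))\le C\rho^2,\qquad\int_0^1p_t(x)\,\frac{dt}t\le C.$$
2. $|\nabla^\xi f_t|\le\sqrt{p_t(x)\,e_t(\xi)}+C\sqrt t$.
3. $\big|\,[m]^2-\frac1{8\pi}\int e_t\,dm\,\big|\le C\int f_{2t}\,d\mu+Ct$. *In particular,*
$$\int e_t\,dm\le C\qquad\text{and}\qquad [m]^2\ge-C\int\theta\,d\mu .$$

*Proof.* 1) All integrals here are against $dm(\eta)$. Applying (2) to $G_tu$ gives
$$\int G_t=\frac1{4t}\int|u^\top|^2G_t+O\Big(\int r^2G_t\Big).$$
Since $|u|\le r$, it follows that for all $t>0$
$$t\,\partial_tf_t=\int\Big(\frac{r^2}{4t}-1\Big)G_t\ \ge\ \frac14p_t-C\int r^2G_t.\tag{3}$$
The equality in (3) says that $\int r^2G_t=4t(t\,\partial_tf_t+f_t)$. Substituting this into the inequality gives $\partial_tf_t\ge-4Cf_t$.

So $F_t$ is nondecreasing for $\Lambda=4C$, and $f_t$ is uniformly bounded for $t\le2$. The moment bounds follow from $r^kG_t\le Ct^{k/2}G_{2t}$, and the bound on $\mu(D_\rho)$ follows by taking $t=\rho^2$. Finally, (3) now gives $p_t/t\le4\partial_tf_t+C$, which we integrate.

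2) Let $v\in\xi$ be a unit vector and put $V=P^*v$. Then $df_t(v)=\frac1{2t}\int\langle u,V\rangle G_t$. Applying (2) to $G_tV$ gives
$$\frac1{2t}\int\langle u^\top,V\rangle G_t=O\Big(\int rG_t\Big)=O(\sqrt t).$$
Hence
$$df_t(v)=\frac1{2t}\int\langle u^\perp,V^\perp\rangle G_t+O(\sqrt t).$$
Where $u\neq0$ the map $P$ is an isometry, so
$$|V^\perp|=|v\wedge P\eta|=|v\wedge(P\eta-\xi)|\le|\xi-P\eta|.$$
The Cauchy–Schwarz inequality completes the proof.

3) Put $h_t(x)=\int H_t(x,y)\eta\,dm(\eta)$. The heat flow preserves cohomology classes, so every closed 2-form $\beta$ satisfies
$$\int_X\beta\wedge *h_t=\int(e^{-t\Delta}\beta)(\eta)\,dm=\beta([m]).$$
Thus $*h_t$ is closed and Poincaré dual to $[m]$, and
$$[m]^2=\iint\langle*\xi,H_t\eta\rangle\,dm(\xi)\,dm(\eta).$$
By (H),
$$H_t=\frac{G_t}{4\pi t}\big(P+O(t+r^2)\big)+O(t).$$
Since $*\xi=\omega_x-\xi$, equation (1) gives
$$\langle*\xi,P\eta\rangle=1-\langle\xi,P\eta\rangle+O(r^2)=\tfrac12|\xi-P\eta|^2+O(r^2).$$
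Substitute these two formulas and use $(1+r^2/t)G_t\le CG_{2t}$. This proves the first inequality. The other two follow because $e_t\ge0$ and $f_{2t}\to\theta$ boundedly. ∎

For integrable $J$, the next statement follows from the theorems of Siu and Demailly on closed positive currents.

**Proposition 3.B.** *An extremal complex cycle with $[m]^2<0$ is a positive multiple of a curve.*

*Proof.* **Step 1: The density is constant.** By part 1 of the lemma, $\int_0^1(\int p_t\,d\mu)\,dt/t<\infty$. So $\int p_t\,d\mu\to0$ along some sequence $t\to0$. Along this sequence, parts 2 and 3 give
$$\int|\nabla^\xi f_t|\,dm\le\Big(\int p_t\,d\mu\Big)^{1/2}\Big(\int e_t\,dm\Big)^{1/2}+C\sqrt t\longrightarrow0.$$
For every 1-form $\alpha$ we have $\int d(f_t\alpha)(\xi)\,dm=0$, and hence
$$\int\theta\,d\alpha(\xi)\,dm=\lim\int f_t\,d\alpha(\xi)\,dm=-\lim\int(df_t\wedge\alpha)(\xi)\,dm=0.$$

Thus $\theta m$ is a complex cycle. As $\theta$ is bounded and $m$ is extremal, $\theta$ is constant almost everywhere. The constant is positive by part 3, because $[m]^2<0$. We rescale $m$ so that $\theta=1$ almost everywhere.

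Being a decreasing limit of the continuous functions $F_t$, the density is upper semicontinuous. So $\theta\ge1$ on $S=\operatorname{supp}\mu$, and $Z=\{\theta\ge1+\delta\}$ is closed and $\mu$-null. By (A), $\Sigma=S\setminus Z$ is a nonempty smooth minimal surface of finite area, with complex tangent planes.

**Step 2: The set $Z$ is finite.** For small $s>0$ put
$$L=\log\frac1s,\qquad w=\int_s^1(F_t-1)\,\frac{dt}t .$$
Then $w\ge0$ on $S$. Also $\int w\,d\mu=o(L)$, since $F_t\to1$ boundedly almost everywhere. Parts 1 and 2 of the lemma and Cauchy–Schwarz give $|\nabla^\xi w|^2\le C\int_s^1e_t\,dt/t+C$. By part 3,
$$\int|\nabla^\xi w|^2\,dm\le CL.\tag{4}$$
We show that each point of $Z$ uses up a definite share of this bound.

Fix $x\in Z$, and regard $r$ and $u$ as functions of $y$. We have $w(x)\ge\delta L$. Moreover $|\nabla f_t|\le\frac1{2t}\int rG_t\le Ct^{-1/2}$, so $|\nabla w|\le Cs^{-1/2}$. Therefore, for small $s$, we have $w\ge\delta L/2$ on $D_{\sqrt s}(x)$. This ball has measure at least $s$, because $\theta(x)>1$.

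Next,
$$\operatorname{div}_\eta\frac u{s+r^2}=\frac{2+O(r^2)}{s+r^2}-\frac{2|u^\top|^2}{(s+r^2)^2}\ge\frac{2s}{(s+r^2)^2}-C.\tag{5}$$
Let $0\le\beta\le1$ be a cutoff function equal to $1$ near $x$. Applying (2) to $\beta wu/(s+r^2)$, we obtain for small $s$
$$\frac{\delta L}4\le\int\frac{2s\,\beta w}{(s+r^2)^2}\,d\mu\le C_\beta\int w\,d\mu+\int\frac{\beta\,|\nabla^\eta w|}{\sqrt{s+r^2}}\,dm .$$
The first term on the right is $o(L)$. The bound $\mu(D_\rho)\le C\rho^2$ gives $\int(s+r^2)^{-1}d\mu\le CL$. By Cauchy–Schwarz, for all sufficiently small $s$,
$$\int\beta^2|\nabla^\eta w|^2\,dm\ge cL,$$
where $c>0$ is independent of $x$ and $\beta$. Given finitely many points of $Z$, choose cutoffs with disjoint supports. By (4), there are at most $C/c$ points.

**Step 3: Filling in the punctures.** Let $A$ be the second fundamental form of $\Sigma$. At $\xi=T_x\Sigma$, the derivative of the map $y\mapsto P(T_y\Sigma)$ has norm $|A(x)|$, so Taylor's formula gives $e_t(\xi)\to2|A(x)|^2$. Fatou's lemma and part 3 then give $\int_\Sigma|A|^2<\infty$.

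Divide the metric of $\Sigma$ by $\prod_{x\in Z}r(x,\cdot)^2$. The new metric is complete, since $\Sigma$ is closed in $X\setminus Z$. As $\Sigma$ is minimal, the new curvature form is the old area form multiplied by
$$K_\Sigma+\sum_{x\in Z}\operatorname{div}_{T\Sigma}\frac{u(x,\cdot)}{r(x,\cdot)^2}.$$
By the Gauss equation and (5) with $s=0$, this function is at least $-C-|A|^2$. Its negative part is therefore integrable.

By (Hu), any connected component of $\Sigma$ is a closed Riemann surface with finitely many points removed. By (J), its inclusion into $X$ extends to a curve $\Gamma$. The cycle of $\Gamma$ is at most $m$, so by extremality the two are proportional. ∎

**Remark 3.C.** Steps 2 and 3 could be replaced by the regularity theorem of Rivière and Tian [RT] for integral cycles. We have included them so that nothing deeper than Allard's theorem is needed.

*Proof of Theorem 2.C.* Suppose that no form in the class $a$ tames $J$. The closed forms in $a$ then give an affine subspace of $C(\mathbb P)$ that misses the open convex cone of positive functions. By the Hahn–Banach theorem there is a nonzero signed measure $m$ that is nonnegative on the cone and nonpositive on the subspace. Thus $m\ge0$, $m$ annihilates exact forms, and $a([m])\le0$.

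The complex cycles of mass $1$ form a weak-$*$ compact convex set. By the Krein–Milman theorem, the minimum of $a([m])$ on this set is attained at an extreme point. So we may assume that $m$ is extremal, with $\omega([m])=1$ and $a([m])\le0$.

Since $b_2^+=1$, the intersection form is Lorentzian, and $a$ lies in the open forward light cone. If $[m]^2\ge0$, then $[m]$ is dual to a nonzero element of the closed forward cone, which forces $a([m])>0$. Hence $[m]^2<0$. By Proposition 3.B, $m$ is a positive multiple of a curve of negative square. This contradicts the hypothesis on $a$. ∎

### From taming forms to balls

Choose disjoint closed Darboux balls $U_1,\dots,U_N\subset M$, and an $\Omega$-compatible $J$ that is standard on them. Let $\Theta:(\overline M,\overline J)\to(M,J)$ be the complex blow-up at their centres. Denote the exceptional curves by $E_q$ and their Poincaré duals by $e_q$.

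We normalize $d^c$ by $dd^c|z|^2=\omega_{std}$. On each punctured ball put $\ell=\log|z|^2$. The form $\tau=dd^c\ell$ extends smoothly to the blow-up, is nonnegative on complex lines, and has integral $\pi$ over $E_q$.

The following lemma is a variant of the blow-down construction of [MP]. Because $\overline J$ is fixed, it involves no family of forms on $\overline M$.

**Lemma 3.D.** *Suppose that $\overline J$ is tamed by a symplectic form $\sigma$ in the class $\pi\big([\Theta^*\Omega]-\sum\kappa_q^2e_q\big)$. Then $(M,\pi\Omega)$ admits a packing by balls of any radii $0<\lambda_q<\kappa_q$.*

*Proof.* We work in one ball and drop the index $q$. On $\Theta^{-1}(U)$ we can write $\sigma=\kappa^2\tau+d\alpha$, with $\alpha$ a smooth 1-form. Choose $\lambda<\nu<\kappa$. For $\epsilon>0$ set
$$b=\frac{\nu^2|z|^2}{\epsilon^2+|z|^2},\qquad\sigma_\epsilon=d(b\,d^c\ell).$$
The form $\sigma_\epsilon$ is the pull-back of $\omega_{std}$ by $z\mapsto\nu z/\sqrt{\epsilon^2+|z|^2}$. It is a Kähler form on $\mathbb C^2$, and $\sigma_\epsilon\ge b\tau$ on complex lines.

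For a nondecreasing cutoff function $\chi(\ell)$, consider the closed form
$$\sigma'=d\big(\chi(\kappa^2d^c\ell+\alpha)+(1-\chi)\,b\,d^c\ell\big)=\chi\sigma+(1-\chi)\sigma_\epsilon+\chi'\psi,$$
where $\psi=(\kappa^2-b)\,d\ell\wedge d^c\ell+d\ell\wedge\alpha$. We claim that $\sigma'$ tames $J$ if $\chi$ varies slowly enough.

For a tangent vector $v$, define $h,k\ge0$ by $h^2=\tau(v,Jv)$ and $k^2=(d\ell\wedge d^c\ell)(v,Jv)$. The form $\tau+\omega_{std}$ defines a metric on the blown-up ball, and $\omega_{std}=|z|^2(\tau+d\ell\wedge d^c\ell)$. Hence $|\alpha(v)|+|\alpha(Jv)|\le C(h+|z|k)$. It follows that
$$\psi(v,Jv)\ge(\kappa^2-\nu^2)k^2-Ck(h+|z|k)\ge-C_1h^2\qquad\text{for }0<|z|\le\rho_1,$$
where $C_1$ and the small radius $\rho_1$ do not depend on $\epsilon$.

Now make the following choices, in order:

- $0<c<\lambda^2$ such that $\sigma(v,Jv)\ge ch^2$;
- $\chi$ with $0\le\chi'\le c/(2C_1)$, equal to $1$ for $|z|\ge\rho_1$ and to $0$ on some ball $|z|\le\rho_2$;
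- $\epsilon$ so small that $b>\lambda^2$ for $|z|\ge\rho_2$.

On the shell $\rho_2\le|z|\le\rho_1$, the value of $\chi\sigma+(1-\chi)\sigma_\epsilon$ on $(v,Jv)$ is positive for $v\ne0$ and is at least $ch^2$. The term $\chi'\psi$ removes at most half of it. This proves the claim.

Doing this in every ball gives a symplectic form $\sigma'$ on $M$ that tames $J$. It equals $\sigma_\epsilon$ on each set $\{|z|\le\rho_2\}$, so it contains the required balls. Outside the $U_q$ it equals $\sigma$. Since $H^2(M)\to H^2(M\setminus\bigcup U_q)$ is injective, $[\sigma']=[\pi\Omega]$. The segment from $\sigma'$ to $\pi\Omega$ consists of cohomologous forms taming $J$, and Moser's theorem completes the proof. ∎

## 4. Proof of the main theorem

Theorem 2.B is a consequence of the following statement.

**Theorem 4.A.** *Suppose that $b_2^+(M)=1$ and $0<d_\Omega\le\infty$. Let $0<\lambda_1,\dots,\lambda_N<\sqrt{d_\Omega}$ satisfy $\sum\lambda_q^4<2Vol(M,\Omega)$. Then:*

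1. *The class $[\Theta^*\Omega]-\sum\lambda_q^2e_q$ contains a symplectic form.*
2. *$(M,\pi\Omega)$ admits a packing by balls of radii $\lambda_1,\dots,\lambda_N$.*

*Proof.* We choose $\overline J$ generically and check the hypotheses of Theorem 2.C for the class $a=[\Theta^*\Omega]-\sum\lambda_q^2e_q$. The computation in Step 2 is Biran's.

**Step 1: The curves of negative square.** Let $\beta_q$ be a cutoff function supported in the interior of $U_q$ and equal to $1$ near its centre. For small $\epsilon>0$, the form $\Omega+\epsilon\sum dd^c(\beta_q\ell)$ extends to a symplectic form $\overline\Omega$ on $\overline M$ compatible with $\overline J$. Its class is $[\Theta^*\Omega]-\pi\epsilon\sum e_q$. We have $b_2^+(\overline M)=1$ and, for small $\epsilon$,
$$a^2=2Vol(M,\Omega)-\sum\lambda_q^4>0,\qquad a\cdot[\overline\Omega]=2Vol(M,\Omega)-\pi\epsilon\sum\lambda_q^2>0.$$

On $W=M\setminus\bigcup U_q$ we have $\overline\Omega=\Omega$. Perturb $J$ there as in (J). A curve that misses $W$ projects to a point of some $U_q$, so it is $E_q$, and $a(E_q)=\lambda_q^2>0$.

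Let $\Gamma$ be any other curve with $\Gamma\cdot\Gamma<0$, and let $g$ be its genus. Write $\bar c_1=c_1-\sum e_q$ for the first Chern class of $\overline M$. By (J),
$$-1\ge\Gamma\cdot\Gamma\ge\bar c_1(\Gamma)+2g-2\ge g-1.$$
Therefore $g=0$, $\Gamma\cdot\Gamma=-1$ and $\bar c_1(\Gamma)=1$.

**Step 2: The class $a$ is positive on $\Gamma$.** Write $[\Gamma]=B-\sum n_qE_q$ with $B\in H_2(M;\mathbb Z)$, and put $n=\sum n_q$. Then $n_q=\Gamma\cdot E_q\ge0$ and $\Omega(B)=\overline\Omega(\Gamma)+\pi\epsilon n>0$.

If $n=0$, then $a(\Gamma)=\Omega(B)>0$. If $n\ge1$, then $c_1(B)=n+1\ge2$ and $B\cdot B=\sum n_q^2-1\ge0$. So $B\in\mathcal D_\Omega$, in particular $d_\Omega<\infty$, and
$$a(\Gamma)=\Omega(B)-\sum\lambda_q^2n_q\ge d_\Omega(n+1)-d_\Omega n>0.$$

By Theorem 2.C, the class $a$ contains a symplectic form taming $\overline J$. This proves part 1. For part 2, run the same argument with numbers $\kappa_q>\lambda_q$ that still satisfy the hypotheses. Then multiply the resulting form by $\pi$ and apply Lemma 3.D. ∎

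*Proof of Theorem 2.B.* Rescaling $\Omega$ does not change $v_N$. In $(M,\pi\Omega)$, $N$ balls of radius $\lambda$ cover the fraction $N\lambda^4/2Vol(M,\Omega)$ of the volume. Apply Theorem 4.A and let $\lambda^4$ increase to $\min\{d_\Omega^2,\,2Vol(M,\Omega)/N\}$. ∎

## 5. Examples

We recover two applications from [B1].

Give $\mathbb CP^2$ the Fubini–Study form for which a line has area $1$. Then $d_\Omega=\frac13$ and $2Vol=1$.

**Corollary 5.A.** *$\mathbb CP^2$ has a full packing by $N$ equal balls for every $N\ge9$.*

Give $S^2\times S^2$ the product form whose factors have areas $\alpha\le\beta$. A class in $\mathcal D_\Omega$ has bidegree $(n_1,n_2)$ with $n_1n_2\ge0$ and $n_1+n_2\ge1$, so both entries are nonnegative. Hence $d_\Omega\ge\alpha/2$, while $2Vol=2\alpha\beta$.

**Corollary 5.B.** *This manifold has a full packing by $N$ equal balls for every $N\ge8\beta/\alpha$.*
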